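\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Tame weak solutions of the Euler equations]{Global existence of tame weak solutions of the three-dimensional incompressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

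\begin{abstract}
We show that the 3D Euler equations have global finite-energy solutions for which $\partial_tu$, $\nabla u$, $|u||\nabla u|$ and the pressure gradient are locally in $L^p$ of space-time, for some $p>1$. No symmetry or smallness is assumed, and the initial velocity needs only an arbitrarily small fraction of a derivative. The equations hold almost everywhere, the particle trajectories obey Newton's law, and the vorticity is a weak solution of the vorticity equation. This answers the question of global existence of tame weak solutions, raised by Bronzi, Lopes Filho and Nussenzveig Lopes. The solutions are not unique, and they need not satisfy the energy inequality.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be $\R^3$, $\R^2\times\T$ or $\T^3$, where $\T=\R/\mathbb Z$. The velocity $u$ and the pressure $P$ of an ideal incompressible fluid in $\Omega$ satisfy
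\begin{equation}\label{E}
\partial_tu+(u\cdot\nabla)u+\nabla P=0,\qquad \di u=0,\qquad u|_{t=0}=u_0 .
\end{equation}
As long as the flow is smooth, its vorticity $\omega=\curl u$ is transported and stretched:
\begin{equation}\label{Vor}
\partial_t\omega+(u\cdot\nabla)\omega=(\omega\cdot\nabla)u .
\end{equation}

Smooth data give rise to smooth solutions for a short time \cite{Kato}, and singularity formation has recently been announced, see \cite{ABC,OAI}. A global theory must therefore allow weaker solutions. Using the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}, Wiedemann \cite{W} constructed global weak solutions for all periodic $L^2$ data, and Demmel and Wiedemann \cite{DW} have obtained such solutions with the energy inequality. The vorticity of these solutions is only known to lie in $H^{-1}$, so the transport and stretching terms in \eqref{Vor} have no meaning. Bronzi, Lopes Filho and Nussenzveig Lopes \cite{BLN} call a weak solution of \eqref{E} \emph{tame} if its vorticity solves \eqref{Vor} weakly, and they single out the global existence of tame solutions as an open problem.

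Global existence for the vorticity formulation is known under symmetries which neutralize the stretching term: for axisymmetric flows without swirl, see \cite{CK}, and for helical flows without swirl, see \cite{ET,BLN,JLN}. Without symmetry no a priori bound on the vorticity is known. Convex integration can produce integrable vorticity, see \cite{BV} for the Navier--Stokes equations and \cite{BCK} for planar Euler flows, but these constructions do not make $|u||\omega|$ integrable. The integral of $|u||\nabla u|$ scales like the square of the $H^{1/2}$ norm, and the intermittent schemes of \cite{BMNV,NV} stop just short of that regularity.

Our main result, Theorem \ref{main}, solves the problem without any symmetry. Suppose that $u_0\in L^2(\Omega)$ is divergence free and that, for some $\sigma\in(0,1]$,
\begin{equation}\label{data}
\sup_{0<|h|\le1}|h|^{-\sigma}\|u_0(\cdot+h)-u_0\|_{L^1\cap L^2}<\infty .
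\end{equation}
We prove that \eqref{E} has a solution $u\in C([0,\infty);L^2(\Omega))$ such that, for some $p>1$,
\begin{equation}\label{reg}
\partial_tu,\quad\nabla u,\quad |u||\nabla u|,\quad\nabla P\ \in\ L^p_{loc}(\Omega\times[0,\infty)).
\end{equation}
Such a solution is tame, and it satisfies \eqref{E} almost everywhere. Condition \eqref{data} holds for all data in $H^\sigma(\T^3)$. In $\R^3$ it holds for Schwartz data, for compactly supported vorticity in $L^q$ with $q>6/5$, and for compactly supported vortex sheets with bounded velocity.

The proof is an iteration which removes a Reynolds stress. To obtain \eqref{reg} we must make the error \emph{force}, and not only the stress, decay in $L^1$. A thin pipe flow does not achieve this. It exerts its force on a thin set, so it can approximate a smooth force only weakly. We use instead a thin swirling ring, which carries a small circulation and is surrounded by a much thicker sheath of opposite circulation. When the ring travels at the right speed, the Magnus force on the core cancels the centrifugal force of the swirl. What remains is the Magnus force on the sheath, which is smooth on a scale independent of the core. Sums of these forces approximate a given force in a strong norm.

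Several ingredients come from earlier work. Travelling vortices were introduced into convex integration by Bru\`e, Colombo and Kumar \cite{BCK}. Pipe flows transported by the background velocity go back to \cite{DaSz}. Their intermittent version, with locally defined amplitudes and time scales and a careful placement, is developed in \cite{BMNV}. Compactly supported stresses and the role of angular momentum appear in \cite{IO}. The effect of axial flow on the speed of a filament is classical \cite{MS}, and our description of the core is the Shafranov shift of plasma physics \cite{Sh}.

The article has four further sections. In Section \ref{s2} we fix notation and define the approximate solutions. In Section \ref{s3} we construct the rings, superpose them, and place them in a background flow. In Section \ref{s4} we prove a first existence theorem, which turns an approximate solution into an exact one. In Section \ref{s5} we deduce the existence theorem for the Cauchy problem.

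\section{Preliminaries}\label{s2}

A divergence-free field $u\in C([0,\infty);L^2)$ is a weak solution of \eqref{E} if $u(0)=u_0$ and $\partial_tu+\di(u\otimes u)$ vanishes on divergence-free test fields.

\begin{definition}
A weak solution is \emph{tame} if $\omega$ and $|u||\omega|$ belong to $L^1_{loc}(\Omega\times[0,\infty))$ and, for all $\phi\in C_c^\infty(\Omega\times[0,\infty);\R^3)$,
\begin{equation}\label{weakvor}
\int_0^\infty\!\!\int_\Omega\big(\omega\cdot\partial_t\phi+\omega\cdot(u\cdot\nabla)\phi-u\cdot(\omega\cdot\nabla)\phi\big)\,dxdt+\int_\Omega u_0\cdot\curl\phi(\cdot,0)\,dx=0 .
\end{equation}
\end{definition}

A \emph{stress} is a symmetric matrix field. For a vector field $Y$ we set $\cD Y=\nabla Y+\nabla Y^T-(\di Y)I$, so that $\di\cD Y=\Delta Y$. We recall two standard facts; for a sharper form of the first, see \cite{IO}.

\begin{lemma}\label{sym}
Let $F\in C_c^\infty((-5,5)^3;\R^3)$ satisfy $\int F=0$ and $\int x\times F=0$. Then $F=\di S$ for a stress $S\in C_c^\infty((-5,5)^3)$, which depends linearly on $F$ and satisfies $\|S\|_{C^k}\le C_k\|F\|_{C^{k+1}}$.
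\end{lemma}

\begin{proof}
Fix an even product bump function $\varphi$ of integral one. Integrating in one variable at a time, we write any test function $h$ as $(\int h)\varphi$ plus the divergence of a test field. Doing this twice gives $F_i=-M_{ij}\partial_j\varphi+\partial_j\partial_kH^i_{jk}$, where $H^i_{jk}=H^i_{kj}$ and $M_{ij}=\int x_jF_i$ is symmetric. Take $S_{ij}=-M_{ij}\varphi+\partial_k(H^i_{jk}+H^j_{ik}-H^k_{ij})$.
\end{proof}

\begin{lemma}\label{push}
Let $X$ be the flow of a smooth divergence-free field $\tilde u$. For a vector field $W$ and a stress $T$ put $X_*W=(\nabla X\,W)\circ X^{-1}$ and $X_*T=(\nabla X\,T\,\nabla X^T)\circ X^{-1}$. If $\di W=0$ and $\partial_tW+\di T=f$, then $w=X_*W$ is divergence free and
\[
\partial_tw+\di(\tilde u\otimes w+w\otimes\tilde u+X_*T)=X_*f+(T_{jk}\partial_j\partial_kX)\circ X^{-1}+2(w\cdot\nabla)\tilde u .
\]
\end{lemma}

\begin{proof}
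We have $\partial_tw+(\tilde u\cdot\nabla)w-(w\cdot\nabla)\tilde u=X_*\partial_tW$. Since $X$ preserves volume, Piola's identity gives $\di w=0$ and $\di X_*T=X_*\di T+(T_{jk}\partial_j\partial_kX)\circ X^{-1}$.
\end{proof}

We will use four small absolute constants $b$, $g$, $\e_1$ and $p-1$. They are chosen in this order, each sufficiently small in terms of the preceding ones. We set
\[
N=10^5,\qquad s=b^{400},\qquad\lambda=s^{3/2}b^4=b^{604}.
\]
The letter $C$ denotes constants independent of all four. The notation $A\lesssim B$ allows a constant which depends on $b$, \emph{but not on $g$, $\e_1$ or $p$}. Constants may depend on the order of differentiation, and $\partial^\gamma$ is a space-time derivative.

The length scale, the velocity scale and the size of the error will all vary from point to point.

\begin{definition}\label{state}
A \emph{state} $(u,R,r,U,E)$ consists of a smooth divergence-free field $u$, a smooth stress $R$, and positive locally Lipschitz functions $r,U,E$ on $\Omega\times(0,\infty)$, such that
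\begin{itemize}
\item[(i)] $\partial_tu+\di(u\otimes u)-\di R$ is a gradient;
\item[(ii)] $U\ge1$, $r\le10^{-4}\min\{t,1\}$, and $\e:=E/U^2\le g^4$;
\item[(iii)] $r|\nabla h|+rU^{-1}|\partial_th|\le10^{-4}h$ for $h=r,U,E$;
\item[(iv)] $|\partial_t^j\nabla^ku|\le gU^{1+j}r^{-j-k}$ for $j+k\le N+2$, and $|\partial_t^j\nabla^kR|\le EU^jr^{-j-k}$ for $j+k\le N$.
\end{itemize}
Its \emph{weight} is
\[
\Phi=\int_0^\infty\!\!\int_\Omega\big(M\e^{7/8}+\e^{1/50}\big)\Big(\frac{U^2}{r}\Big)^pe^{-|x|-t}\,dxdt,
\]
where $|x|$ is the distance to the origin in $\Omega$ and $M=M(b,g,\e_1)$ is a large constant.
\end{definition}

Let $r_i,U_i,\e_i$ be the values of $r,U,\e$ at a point $(x_i,t_i)$. The \emph{frame} at this point has its origin there, and measures length in units of $r_i$, time in units of $r_i/U_i$, velocity in units of $U_i$ and stress in units of $U_i^2$. This rescaling preserves (i). Let $Q^i_k$, or simply $Q_k$, be the cube $(-k,k)^4$ of the frame. By (iii), the functions $r,U,E$ vary by less than ten percent on $Q_{100}$, and there $\|u\|_{C^{N+2}}\le Cg$ and $\|R\|_{C^N}\le C\e_i$.

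Choose a maximal family of points for which the cubes $Q^i_{1/5}$ are disjoint. We refer to the indices $i$ as \emph{cells}. The cubes $Q_1^i$ cover $\Omega\times(0,\infty)$. Each $Q^i_{10}$ meets at most $C$ cubes $Q^j_{10}$, and $\e_j/\e_i\in[1/2,2]$ for these. A partition of unity gives $R=\sum_iR_i$, where $R_i$ is supported in $Q^i_2$ and $\|R_i\|_{C^N}\le C\e_i$ in the $i$-th frame.

\section{Shielded vortex rings}\label{s3}

Throughout this section $\e\in(0,g^4]$ is a number. We use two types of ring, with radii $a\le\bar a$ given by
\[
\text{type I, if }\e\ge\e_1:\quad a=\bar a=g^{1/2}\e;\qquad\quad
\text{type II, if }\e<\e_1:\quad a=\e^{0.95},\ \ \bar a=\e^{0.9}.
\]
Rings of type I are accurate, while for rings of type II the integral of $|u||\nabla u|$ is small. For $a\lesssim d\lesssim1$ we define the following bounds for velocity, stress and force:
\begin{align*}
\cW(d)&=\frac{\e^{1/2}}a\Big(\frac ad\Big)^{20}+\frac\e d+\min\Big\{1,\frac{\bar a}d\Big\}^{20},\\
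\cS(d)&=g^{1/2}\frac\e d+\mathbf 1_{\rm type\ II}\Big(\frac\e d\min\Big\{1,\frac{\bar a}d\Big\}^{20}+\min\Big\{\frac d{\bar a},\frac{\bar a}d\Big\}^{20}\Big),\\
\cF(d)&=g^{1/2}\e\Big(\frac a{d^3}+\frac1d\Big)+\frac{\e^{3/2}}{d^2}.
\end{align*}
Directly from these formulas,
\begin{equation}\label{env}
\cW\lesssim\frac{\e^{1/2}}d,\qquad g(\cW+\cW^2+\cS)\lesssim\cF,\qquad d^2\cF(d)+\int_a^{30}\cF(\rho)\rho\,d\rho\lesssim g^{1/2}\e .
\end{equation}

\subsection{A single ring}
Let $e$ be a unit vector and let $(\varrho,\varphi,z)$ be cylindrical coordinates with axis $e$. Fix $\vartheta\in C_c^\infty((-1,1))$ with $\int\vartheta^2=1$, and put $c=\vartheta^2$ and $Z(t)=\int_{-\infty}^tc$. The ring is the moving circle $y=0$, where
\[
y=(y_1,y_2)=(\varrho-1,z-Z(t)).
\]
In this subsection $d=a+|y|$. We write $h=\mathcal O(\mathcal A)$ if $|(\partial_t+c\partial_z)^j\nabla^kh|\lesssim\mathcal A\,d^{-k}$ for all $j,k$.

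\begin{prop}\label{ring}
There is a function $G\in C_c^\infty(\{|x|<2\})$ satisfying
\begin{equation}\label{G}
\int G=2\pi^2,\qquad\|G\|_{L^1}\le C|\log b|,\qquad|\nabla^kG|\le Cs^{-2-k},
\end{equation}
for which the following holds, with $\cG_e(x,t)=c(t)G(x-Z(t)e)$. If $\e\lesssim\Gamma\le\e$, there are a divergence-free field $W$, a function $\Pi$, stresses $S,S^c$ and a force $f$, all smooth and supported in $\{|x|,|t|\le3\}$, such that
\begin{equation}\label{ringeq}
\partial_tW+\di\big(W\otimes W+\Pi I+\Gamma\cG_e\,e\otimes e-S-S^c\big)=f .
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] $W=\mathcal O(\cW)$, $\Pi=\mathcal O(g^{-1/2}\e/d)$, $S=\mathcal O(\cS)$, $S^c=\mathcal O(\e/d)$ and $f=\mathcal O(\cF)$;
\item[(ii)] $\int x\times W\,dx$ and its time derivatives are $\lesssim\e^{1/2}a$;
\item[(iii)] $S^c$ is supported where $|y|\le2s$ and $1\le|t|\le1+\lambda/b$, and
\[
|\partial^\gamma S^c|\le C\,\Gamma\,b\lambda^{-1}|\log d|\,\min\{d,\lambda/b\}^{-|\gamma|}.
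\]
\end{itemize}
\end{prop}

\begin{proof}
We identify meridional vectors with vectors of the $y$-plane. A stream function $\psi$ defines the divergence-free field $\varrho^{-1}\nabla^\perp\psi=\curl(\varrho^{-1}\psi e_\varphi)$, where $\nabla^\perp=(-\partial_2,\partial_1)$. Its planar curl is $\cL\psi=\di_y(\varrho^{-1}\nabla\psi)$. Let $\chi$ be a radial cutoff, equal to $1$ for $|y|\le1/2$ and supported in $|y|<1$.

\emph{Step 1: the circulation and its sheath.} Near $y=0$ the operator $\cL$ has a fundamental solution of the classical form \cite[Chapter 5]{Ga}
\[
\cL(A\log|y|+B)=2\pi\delta_0,\qquad A,B\text{ analytic},\quad A(0)=1,\quad B(0)=0 .
\]
Write $\eta=y/a$ and $\rho=|\eta|$, and fix a smooth radial function $L(\eta)$ equal to $\log\rho$ for $\rho\ge1/4$. Let $\psi_a$ be $\chi(y/s)\big(A(\log a+L(\eta))+B\big)$, plus a multiple of a fixed bump function of $y/s$ supported in $s/2<|y|<s$. The multiple is chosen so that $\int\varrho^{-1}\psi_a\,dy=0$. Then $|\nabla^k\psi_a|\le C|\log d|d^{-k}$, and $V_a=\varrho^{-1}\nabla^\perp\psi_a=\mathcal O(1/d)$. In the \emph{core} $\rho\le1$,
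\begin{equation}\label{core}
\psi_a-\log a=L+\mathcal O(a|\log a|),\qquad a^2\cL\psi_a=\Delta L+\mathcal O(a).
\end{equation}
For $\rho\ge1/4$ we have $\cL\psi_a=-q$, where $q$ is supported in the \emph{sheath} $s/2\le|y|\le s$.

Put $G=\int_\varrho^\infty q\,d\varrho$. This is a smooth function on $\R^3$, and
\begin{equation}\label{sheath}
-q\,e_\varrho=\nabla G-\di(G\,e\otimes e).
\end{equation}
Since $2\pi\delta_0-q$ is $\cL$ of a compactly supported function, and $\cL(\varrho^2)=0$, we have $\int\varrho^2q\,dy=2\pi$. Thus $\int G\,dx=\pi\int\varrho^2q\,dy=2\pi^2$. The rest of \eqref{G} follows from $|\nabla^kq|\le C|\log s|s^{-2-k}$.

\emph{Step 2: switching the circulation on and off.} Let $\zeta(t)$ equal $1$ for $|t|\le1$ and vanish for $|t|\ge1+\lambda/b$, with $|\zeta^{(k)}|\le C(b/\lambda)^k$. The field
\[
Y^0(y)=y\int_0^1(\varrho^{-1}\psi_a)(\theta y)\,\theta\,d\theta
\]
satisfies $\di_yY^0=\varrho^{-1}\psi_a$ and $|\nabla^kY^0|\le C|\log d|d^{1-k}$ for $|y|\le2s$. For $|y|\ge s$ it is radial, homogeneous of degree $-1$, and has zero flux. So it equals $\nabla^\perp h$ there, with $h$ homogeneous of degree $0$. Subtract $\nabla^\perp((1-\chi(y/2s))h)$ from $Y^0$ and rotate by a right angle. This gives a meridional field $Y$, supported in $|y|\le2s$ and obeying the same bounds, with $\curl Y=\varrho^{-1}\psi_ae_\varphi$. Hence $V_a=\curl\curl Y$, and
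\[
S^c=\zeta'\Gamma\big((\di Y)I-\cD Y\big)
\]
satisfies $\di S^c=\zeta'\Gamma V_a$, as well as (iii) and the bound in (i).

\emph{Step 3: the velocity.} Fix $F\in C_c^\infty((\log\frac13,\log\frac23))$ such that $H(\rho)=F(\log\rho)^2$ has $\int_0^\infty H\rho\,d\rho=1$. The swirl has to be carried along with the ring, and for this we add a stream function $\psi^c$ supported in $|y|\le\bar a$. For type II we take $\psi^c=\chi(y/\bar a)(\varrho^2-1)/2$. For type I we define $\xi(\rho)$ by
\[
\xi'(\rho)=\rho\int_0^\rho\theta^2H'(\theta)\,d\theta,\qquad\xi(1)=-1,
\]
and take $\psi^c=a(\psi_1(\eta)+\eta_1)$, where $\psi_1=\xi\,\partial_1L$. Note that $\xi$ is constant for $\rho\le1/3$ and equals $-\rho^2$ for $\rho\ge2/3$. So $\psi_1$ is smooth, and $\psi_1=-\eta_1$ for $\rho\ge2/3$.

For both types set
\[
\psi=\zeta\Gamma\psi_a+c\psi^c,\qquad V=\varrho^{-1}\nabla^\perp\psi=\zeta\Gamma V_a+cV^c,\qquad\Psi=\psi-\frac c2(\varrho^2-1).
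\]
Thus $\Psi$ is the stream function of $V-ce$. We define $W=V+W_\varphi e_\varphi$, where
\[
\varrho W_\varphi=\vartheta\,\Gamma^{1/2}a^{-1}F(\Psi/\Gamma-\log a)\quad\text{for }\tfrac14<\rho<1,
\]
and $W_\varphi=0$ elsewhere. When $\vartheta\ne0$ we have $\zeta=1$, and in the core
\begin{equation}\label{Psi}
\Psi/\Gamma-\log a=L+\tau\psi_1+\mathcal O(a|\log a|).
\end{equation}
Here $\tau=ca/\Gamma\lesssim g^{1/2}$ for type I, and $\tau=0$ for type II. Therefore $W_\varphi$ is smooth and $W=\mathcal O(\cW)$. Only $W_\varphi$ contributes to the angular momentum, which proves (ii).

\emph{Step 4: the equation.} Since $(V-ce)\cdot\nabla\Psi=0$, the azimuthal component of $\partial_tW+(W\cdot\nabla)W$ is $(\partial_t+c\partial_z)W_\varphi$. It is $\mathcal O(\e^{1/2}/a)$ and supported in the core, so we include it in $f$. The meridional component is
\begin{equation}\label{mer}
\zeta'\Gamma V_a+c'V^c+\nabla\big(\tfrac12|V|^2-cV\cdot e\big)-\varrho^{-1}\big(\cL\psi\,\nabla\Psi+W_\varphi^2e_\varrho\big).
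\end{equation}
The first term is $\di S^c$. The second is $\mathcal O(1)$ and supported in $|y|\le\bar a$, so it is $\mathcal O(\cF)$. In the sheath the last term equals $-c\Gamma qe_\varrho+\mathcal O(\e^2)$. By \eqref{sheath}, it yields the term containing $\cG_e$ in \eqref{ringeq}, with admissible contributions to $\Pi$ and $f$.

For type I we put the third term of \eqref{mer} in the pressure and take $S=0$. It remains to examine the last term in the core. By \eqref{core} and \eqref{Psi} it equals
\[
-\Gamma^2a^{-3}\Big(\zeta^2\Delta L\nabla L+\tau\big(\Delta\psi_1\nabla L+\Delta L\nabla\psi_1+He_1\big)\Big)+\mathcal O\Big(\frac1a+\frac{\e^2|\log a|}{a^2}\Big),
\]
with derivatives taken in $\eta$. The field $\Delta L\nabla L$ is the gradient of a radial function supported in the core. The coefficient of $\tau$ is
\[
\nabla(\psi_1\Delta L+H\eta_1)+\frac{\eta_1}{\rho^2}\Big(\big(\rho L'^2\xi'\big)'-\rho^2H'\Big)\frac\eta\rho ,
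\]
and the second summand vanishes by the choice of $\xi$. The two gradients contribute $\mathcal O(\e^2/a^2)=\mathcal O(g^{-1/2}\e/d)$ to $\Pi$. The remainder is supported in the core, and it is $\mathcal O(\cF)$ because $1/a=g^{1/2}\e/a^2$.

For type II we apply \eqref{mer} with $\psi^c$ omitted from $\psi$, $V$ and $\Psi$, but with the same $W_\varphi$, and we treat $V^c$ separately. The third term again goes into the pressure. In the core the last term is
\[
-\zeta^2\Gamma^2a^{-3}\Delta L\nabla L+c\Gamma a^{-2}(\Delta L-H)e_\varrho+\mathcal O(\cF).
\]
The first summand is a gradient, as before. The radial function $\Delta L-H$ has integral zero, so it equals $\Delta H_1$ with $H_1$ supported in the core. The second summand is therefore $\di\cD(c\Gamma H_1(\eta)e_\varrho)+\mathcal O(\cF)$, and this stress is $\mathcal O(\e/a)$ in the core. The terms which contain $V^c$ are $c'V^c$ and the divergence of
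\[
c\Gamma(V_a\otimes V^c+V^c\otimes V_a)+c^2(V^c\otimes V^c-V^c\otimes e-e\otimes V^c).
\]
Both stresses are supported in $|y|\le\bar a$, and the first is $\mathcal O(\e/d)$. The second equals $-c^2e\otimes e$ for $|y|\le\bar a/2$, where $V^c=e$. Add to it the stress $c^2(\nabla^\perp\otimes\nabla^\perp)(\chi(y/\bar a)y_1^2/2)$. The added stress has zero planar divergence, so its divergence in $\R^3$ is $\mathcal O(1)$ on $|y|\le\bar a$, hence $\mathcal O(\cF)$. The sum is $\mathcal O(1)$ and supported in $\bar a/2\le|y|\le\bar a$. Thus $S=\mathcal O(\cS)$.
\end{proof}

\subsection{Superposition}
Let $e$ range over the six vectors $(e_j\pm e_k)/\sqrt2$, $j<k$, of $\R^3$. The matrices $e\otimes e$ form a basis of the symmetric matrices, and their sum is $2I$. For each $e$, fix a rotated copy of the lattice $sb^2\mathbb Z^3$ in which no nonzero vector is orthogonal to $e$.

A \emph{family} $\nu$ is given by a direction $e$ and a time $t_\nu\in b^2\mathbb Z\cap(-3,3)$. To each family we assign an arbitrary translate of the lattice, and we let $x_n$ run over its points in $(-3,3)^3$. At each $(x_n,t_\nu)$ we will place a ring, shrunk by the factor $b$ in space and time. There are at most $Cb^{-2}$ families and $Cs^{-3}b^{-8}=C\lambda^{-2}$ rings. Given numbers $\Gamma_{\nu,n}$, put
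\[
T_\nu=\sum_n\Gamma_{\nu,n}\,\cG_e\Big(\frac{x-x_n}b,\frac{t-t_\nu}b\Big)\,e\otimes e .
\]

\begin{lemma}\label{sum}
Let $R$ be a stress supported in $Q_2$ with $\|R\|_{C^N}\le C\e$. For any choice of the translates there are numbers $\e\lesssim\Gamma_{\nu,n}\le Cs^3b^4\e$ such that $R-\sum_\nu T_\nu=hI+R^\flat$, where $h$ and $R^\flat$ are supported in $Q_4$ and
\[
|\partial^\gamma R^\flat|\le\e\,b^{N/2}\lambda^{-|\gamma|}\qquad\text{for }|\gamma|\le N .
\]
\end{lemma}

\begin{proof}
Take $0\le\chi\in C_c^\infty(Q_3)$ equal to $1$ on $Q_2$. For a suitable $C$ we have $R+C\e\chi^NI=\sum_eh_e\,e\otimes e$, where $h_e\ge\e\chi^N$ and $|\partial^\gamma h_e|\le C\e\chi^{N-|\gamma|}$.

Fix $e$. The kernel $k_b=(2\pi^2b^4)^{-1}\cG_e(\cdot/b)$ has integral one. On polynomials of degree less than $N$, convolution with $k_b$ is inverted by a finite Neumann series. The inverse has the form $\mathcal P=\sum_{|\gamma|<N}m_\gamma b^{|\gamma|}\partial^\gamma$, with $m_0=1$ and $|m_\gamma|\le C|\log b|^{|\gamma|}$ by \eqref{G}. The function $\mathcal Ph_e$ is positive where $\chi\ge Cb|\log b|$, and it is at least $-\e b^{N-1}$ everywhere. We set
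\[
\Gamma_{\nu,n}=\frac{s^3b^4}{2\pi^2}\max\{\mathcal Ph_e(x_n,t_\nu),\e b^N\}.
\]
Up to an error $C\e b^{N-1}s^{-2}$, the coefficient of $e\otimes e$ in $\sum T_\nu$ is a Riemann sum for $k_b*\mathcal Ph_e$. To evaluate it at a given point, replace $h_e$ by its Taylor polynomial of degree $N-1$ at that point. This costs another error of the same size.

For a polynomial we use Poisson summation twice. In space, the ratio of the mesh $sb^2$ to the scale $sb$ of the kernel is $b$, so each sum may be replaced by the integral with an error smaller than $\e$ times any power of $b$. The resulting function of $t_\nu$ is smooth at scale $b$ and the mesh is $b^2$, so the same holds in time. The integral reproduces the polynomial exactly.

The difference $R^\flat=\sum_eh_e\,e\otimes e-\sum_\nu T_\nu$ thus satisfies $|R^\flat|\le C\e b^{N-1}s^{-2}$. Its derivatives of order $N$ are at most $C\e s^{-2}(sb)^{-N}$. Since $\lambda\le sb^2$, interpolation concludes the proof.
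\end{proof}

\subsection{Rings in a background flow}
Let $u$ be smooth and divergence free, with $\|u\|_{C^{N+2}(Q_{100})}\le Cg$. Mollify it in space-time at scale $\e^{1/4}$, with an even kernel, to obtain $\tilde u$. Let $X$ be the flow of $\tilde u$, with $X={\rm id}$ at $t=0$. On $Q_{20}$,
\begin{equation}\label{flow}
\|u-\tilde u\|_{C^N}\le Cg\e^{1/2},\qquad\|X-{\rm id}\|_{C^{N+2}}\le Cg,\qquad\|X-{\rm id}\|_{C^{N+3}}\le Cg\e^{-1/4}.
\end{equation}
Let $\mathcal C_\nu(t)$ be the image under $X(\cdot,t)$ of the moving circles, of radius $b$, of the family $\nu$. On $Q_7$ set
\[
d_\nu(x,t)=ba+\dist(x,\mathcal C_\nu(t))+(|t|-5)_+,\qquad\cW_\nu=\cW(d_\nu),\qquad\cS_\nu=\cS(d_\nu).
\]
The function $d_\nu$ is $C$-Lipschitz, $d_\nu\le30$, and $d_\nu\ge1$ outside $Q_6$.

\begin{prop}\label{family}
Let $\Gamma_{\nu,n}$ be as in Lemma \ref{sum}. For each $\nu$ there are a divergence-free field $w_\nu$, a function $P_\nu$ and stresses $R_\nu,R^c_\nu$, smooth and supported in $Q_5$, such that
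\[
\partial_tw_\nu+\di(u\otimes w_\nu+w_\nu\otimes u+w_\nu\otimes w_\nu)+\nabla P_\nu=\di(-T_\nu+R_\nu+R^c_\nu).
\]
They satisfy
\begin{align}
|\partial^\gamma w_\nu|&\lesssim\big(\cW_\nu+g^2\mathbf 1_{|\gamma|=N+2}\big)d_\nu^{-|\gamma|},&&|\gamma|\le N+2,\label{west}\\
|\partial^\gamma R_\nu|&\lesssim\cS_\nu d_\nu^{-|\gamma|},&&|\gamma|\le N,\label{Rest}\\
|\partial^\gamma R^c_\nu|&\le C\e b^{198}\,|\log\min\{d_\nu,\lambda\}|\,\min\{d_\nu,\lambda\}^{-|\gamma|},&&|\gamma|\le N.\label{Rcest}
\end{align}
The stress $R_\nu^c$ is supported in $Q_4$, at times within $\lambda$ of $t_\nu\pm b$.
\end{prop}

\begin{proof}
Rescale and translate the fields of Proposition \ref{ring}, with $\Gamma=\Gamma_{\nu,n}$, and apply Lemma \ref{push} to \eqref{ringeq}. For $w_n=X_*W_n$ we find
\begin{multline}\label{one}
\partial_tw_n+\di(\tilde u\otimes w_n+w_n\otimes\tilde u+w_n\otimes w_n)\\
=\di X_*\big(S_n+S_n^c-\Pi_nI-\Gamma_{\nu,n}\cG_{e,n}\,e\otimes e\big)+F_n .
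\end{multline}
Let $x=\hat X(x',t)$ be $X$ composed with the translation which follows the ring. In the variable $x'$ the ring is at rest. By \eqref{env} and \eqref{flow}, the field $\hat F=F_n\circ\hat X$ satisfies $|\partial_t^j\nabla^k\hat F|\lesssim\cF(d)d^{-k}$ for $j+k\le N$. Here $d$ is $ba$ plus the distance to this ring.

We first write $F_n$ as a divergence, up to a smooth remainder. Let $\mathcal N$ be the Newtonian kernel, smoothly cut off to the unit ball, so that $\Delta\mathcal N=\delta_0-\mathcal K$ with $\mathcal K\in C_c^\infty$. Then $F_n=\di\cD(\mathcal N*F_n)+\mathcal K*F_n$. We claim that
\begin{equation}\label{newton}
|\partial^\gamma\cD(\mathcal N*F_n)|\lesssim g^{1/2}\e\,d^{-1-|\gamma|}\qquad\text{for }|\gamma|\le N .
\end{equation}
Consider a point where $d=d_0$, and split $\hat F$ by a cutoff in $x'$, centered at this point and of radius a small multiple of $d_0$. The near part is smooth at scale $d_0$, and contributes $\lesssim\cF(d_0)d_0^{1-|\gamma|}$. For the far part, differentiate $\int\nabla\mathcal N(x-\hat X(x',t))\hat F(x',t)\,dx'$ under the integral sign. It contributes
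\[
\lesssim d_0^{-|\gamma|}\int_{|x'|\le C}\frac{\cF(d(x'))\,dx'}{(d_0+|x-\hat X(x',t)|)^2}\lesssim d_0^{-1-|\gamma|}\int_{ba}^{30}\cF(\rho)\rho\,d\rho,
\]
as we see by integrating first along circles coaxial with the ring. Now \eqref{newton} follows from \eqref{env}. In the same way, the derivatives of $\mathcal K*F_n$ of order at most $N$ in time, and of any order in space, are $\lesssim g^{1/2}\e$.

Next we correct the angular momentum $J(t)=\sum_n\int x\times w_n\,dx$. Write each integral in the variable $x'$, and use \eqref{flow}, $\int\cW\,dx'\lesssim\e$ and Proposition \ref{ring}(ii). We get $\|J\|_{C^{N+1}}\lesssim g\e$ and $\|J\|_{C^{N+2}}\lesssim g\e^{3/4}$. With a bump function $\varphi$ of integral one, put
\[
w_0=-\tfrac12\curl(\varphi(x)J(t)),\qquad w_\nu=w_0+\sum_nw_n .
\]
Then $w_\nu$ has zero momentum and zero angular momentum. By \eqref{one}, the field $\partial_tw_0+\sum_n\mathcal K*F_n$ differs from $\partial_tw_\nu$ by the divergence of a compactly supported stress. So Lemma \ref{sym} writes it as the divergence of a stress whose $C^N$ norm is $\lesssim g^{1/2}\e$.

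We let $R_\nu$ consist of this stress, the stresses in \eqref{newton}, the $X_*S_n$, and the following terms, each of which satisfies \eqref{Rest}.
\begin{itemize}
\item The differences $(\Pi_n\circ X^{-1})I-X_*(\Pi_nI)$ and $T_\nu-X_*T_\nu$. They gain a factor $g$ from \eqref{flow}.
\item The products of $u-\tilde u$ with $w_n$, of size $g\e^{1/2}\cW\lesssim g\e/d$.
\item The products which contain $w_0$, of size $g\e(1+\cW)$.
\item The products $w_n\otimes w_m$, $n\ne m$. By the choice of the lattice, two circles of one family stay at distance $\gtrsim1$. At each point one factor is therefore $\lesssim\e$, and the product is $\lesssim\e^{3/2}/d_\nu$.
\end{itemize}
The bound \eqref{west} follows from Proposition \ref{ring}(i) and \eqref{flow}. Derivatives of $X$ of order $N+3$ occur only when $|\gamma|=N+2$, and they contribute $\lesssim g\e^{-1/4}\cW\lesssim g^2/d$.

Finally, let $R_\nu^c=\sum_nX_*S^c_n$. Each term is supported in a tube of radius $Csb$ and length $Cb$. At most $Cs^2b^3/(sb^2)^3$ of these tubes contain a given point. Since
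\[
s^{-1}b^{-3}\cdot s^3b^4\e\cdot b\lambda^{-1}=\e b^{198},
\]
Proposition \ref{ring}(iii) gives \eqref{Rcest}.
\end{proof}

\section{First existence theorem: states of finite weight}\label{s4}

The following proposition is the iterative step.

\begin{prop}\label{step}
For every state $(u,R,r,U,E)$ of weight $\Phi$ there is a state $(u+w,R',r',U',E')$ of weight $\Phi'\le\Phi/2$, with $U'\ge U$. The function
\[
D=|\partial_tw|+(U+|w|)|\nabla w|+|w|\,U/r
\]
satisfies $\iint D^pe^{-|x|-t}\,dxdt\le C(b,g,\e_1)\,\Phi$. Moreover, at each time,
\begin{equation}\label{fixed}
\int E'\,dx\le\frac14\int E\,dx,\qquad\int|w|^2dx\lesssim\int E\,dx,\qquad\int|w|\,dx\lesssim\int\frac EU\,dx .
\end{equation}
These inequalities also hold with the left sides taken over $\{|x|>\ell+1\}$ and the right sides over $\{|x|>\ell\}$, for any $\ell$.
\end{prop}

\begin{proof}
\emph{Step 1: the new state.} In the frame of each cell $i$, apply Lemma \ref{sum} and Proposition \ref{family} to $R_i$, with $\e=\e_i$. The translates will be chosen in Step 2. From now on $\nu$ and $\mu$ run over the families of all cells. Lengths, velocities and stresses attached to the cell $i$, including $d_\nu$, $\cW_\nu$ and $\cS_\nu$, are defined on $Q_7^i$ and are converted to the units in use. Set
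\[
w=\sum_\nu w_\nu,\qquad R'=\sum_iR_i^\flat+\sum_\nu(R_\nu+R_\nu^c)+\sum_{\nu\ne\mu}w_\nu\otimes w_\mu .
\]
Then $(u+w,R')$ satisfies Definition \ref{state}(i).

Let $\Sigma_i$ be the union of the time slices $t=t_\nu\pm b$ of $Q_4^i$, over the families of the cell $i$. Let $h_i=\exp(-\dist(\cdot,\Sigma_i)/\lambda)$, with the distance measured in the $i$-th frame. For a large constant $K=K(b)$ we define
\begin{align*}
r'&=\min\{\lambda r,\ d_\nu\},&E^0&=E\,(\lambda r/r')^{1/2}\max\{b^{N/3},\ b^{190}h_i\},\\
E^1&=K\max\{\cS_\nu,\ \cW_\nu\cW_\mu\},&E'&=\max\{E^0,E^1\},\\
U'&=\max\{4U,\ K\cW_\nu/g,\ \sqrt{E'}/g^2\}.
\end{align*}
The extrema run over all $i$, $\nu$ and $\mu\ne\nu$ for which the terms are defined.

A term attached to the cell $i$ never realizes $r'$, $E'$ or $U'$ outside $Q_6^i$. Indeed, in the frame of that cell we have there
\[
d_\nu\ge1,\quad h_i\le e^{-1/\lambda},\quad\cS_\nu\lesssim g^{1/2}\e_i,\quad\cW_\nu\lesssim\e_i,\quad\cW_\nu\cW_\mu\lesssim g\,\cS_\mu .
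\]
So the three functions are locally Lipschitz. The logarithm of each term has gradient at most $C/r'$ in the frame of any nearby cell. As $U'\ge U$, property (iii) of Definition \ref{state} holds with $C$ in place of $10^{-4}$. Lemma \ref{sum} and \eqref{west}--\eqref{Rcest} give (iv), if $K$ is large. Here $E^0$ accounts for $R^\flat_i$ and $R^c_\nu$, and $E^1$ for the other terms. Dividing $r'$ by an absolute constant, without changing $U'$ and $E'$, we obtain a state. This multiplies $\Phi'$ by at most $C$, so we keep the notation $r'$ for the function defined above.

\emph{Step 2: the translates.} Choose the translates of all families independently and uniformly modulo their lattices. At any fixed point, the probability that $d_\nu\le\ell$ is $\lesssim\ell^2$, because $X$ is bi-Lipschitz. Put $\delta=3(p-1)\le10^{-3}$ and
\[
[h]=\int_{ba}^{30}h(\rho)\rho^{-\delta}d\rho .
\]
For any function $h$ of $d$ which changes by a bounded factor on dyadic intervals, as all those below do, it follows that
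\begin{equation}\label{exp}
\mathbb E\,h(d_\nu)\lesssim[d\,h],\qquad\mathbb E\,h(d_\nu)d_\nu^{-1-\delta}\lesssim[h].
\end{equation}

In Steps 3 and 4 we attach to each cell $\lesssim1$ nonnegative random variables, and estimate their expectations. Each variable depends on $\lesssim1$ translates, and each translate affects $\lesssim1$ variables. We can therefore select the translates so that every one of these variables is $\lesssim$ its expectation. To do so, fix the translates one at a time. By Markov's inequality each can be fixed so that the conditional expectations which it affects grow by a factor $\lesssim1$, and each variable is affected $\lesssim1$ times.

\emph{Step 3: the weight.} Fix a cell $i$, work in its frame, and write $\e=\e_i$ and $\e'=E'/U'^2$. Only families of neighboring cells matter, and their parameters are comparable to $\e$. We call the cell \emph{weak} if $\e<\e_1/2$. In that case all these families have type II. We claim that
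\begin{equation}\label{claim}
\iint_{Q_1}\e'^{\,\alpha}\Big(\frac{U'^2}{r'}\Big)^pdxdt\le Cb\,\e^\alpha
\end{equation}
for $\alpha=7/8$ in every cell, and for $\alpha=1/50$ in weak cells.

We have $U'^2/r'\le C(b,g)r'^{-3}$. Take $p$ so close to $1$ that $(U'^2/r')^{p-1}\le2r'^{-\delta}$, that $\lambda^{-\delta}\le2$, and that $a^{-\delta}\le2$ for all rings of type I. Put $\kappa=1-\alpha$, $dm=r'^{-1-\delta}dxdt$ on $Q_1$, and $\cV=1+g^{-2}\sum_\nu\cW_\nu^2$. The left side of \eqref{claim} is at most $2\int E'^{\,\alpha}U'^{\,2\kappa}dm$, which is bounded by
\begin{equation}\label{split}
C\int\big((E^0)^\alpha+g^{-4\kappa}E^0\big)dm+C(b)\int\Big((E^0)^\alpha g^{-2\kappa}\sum_\nu\cW_\nu^{2\kappa}+(E^1)^\alpha\cV^\kappa+g^{-4\kappa}E^1\Big)dm .
\end{equation}

We estimate the first integral for arbitrary translates. At each time there are at most $C\lambda^{-2}$ curves, each of length at most $1$. Hence
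\begin{equation}\label{count}
\int_{(-1,1)^3}(\lambda/r')^{8/5}dx\le C .
\end{equation}
Each $\Sigma_j$ consists of at most $Cb^{-2}$ time slices. So, for $\beta\in\{1/50,7/8,1\}$,
\[
\int(E^0)^\beta dm\le C\e^\beta\big(b^{N\beta/3}\lambda^{-1}+b^{190\beta-2}\big)\le Cb\,\e^\beta .
\]
Since $g^{-4\kappa}\e\le\e^\alpha$, the first term of \eqref{split} is at most $Cb\e^\alpha$.

It now suffices to show that the expectation of the second integral is \emph{negligible}, by which we mean $\lesssim g^{1/100}\e^\alpha$. If a family of type II is present, any bound $g^{-C}\e^{\alpha+1/C}$ is negligible, by the choice of $\e_1$. Direct integration gives
\begin{equation}\label{ints}
[d\,\cW]\lesssim\e,\qquad[\cW]\lesssim\e^{0.49},\qquad[\cW^2]\lesssim\begin{cases}g^{-1/2}&\text{for type I},\\ \e^{0.04}&\text{for type II}.\end{cases}
\end{equation}
Let $\Lambda=1+g^{-2}\max_\nu[\cW_\nu^2]$. Then $\Lambda\lesssim g^{-5/2}$, and $\Lambda\lesssim1$ in a weak cell. We have $r'^{-1-\delta}\lesssim1+\sum_\mu d_\mu^{-1-\delta}$. Independence, \eqref{exp} and H\"older's inequality therefore give
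\begin{equation}\label{indep}
\mathbb E\int\cV\,dm\lesssim\Lambda,\qquad\mathbb E\int h(d_\nu)\cV^\kappa dm\lesssim\Lambda^\kappa[h]+g^{-2\kappa}[h\cW_\nu^{2\kappa}].
\end{equation}
There are five contributions.

(a) \emph{The term with $E^0$.} We use $E^0\lesssim\e r'^{-1/2}$ and $\cW\lesssim\e^{1/2}/d$. The expectation is $\lesssim\e^\alpha g^{-2\kappa}\e^\kappa[d^{-\alpha/2-2\kappa}]$. For $\alpha=7/8$ this is $\lesssim g^{1/4}\e^\alpha$. For $\alpha=1/50$ it is $\lesssim g^{-2}\e^\alpha(\e/a)^\kappa$, and $\e/a\lesssim\e^{0.05}$.

(b) \emph{The products $\cW_\nu\cW_\mu$.} By independence and \eqref{ints}, $\mathbb E\int\cW_\nu\cW_\mu\,dm\lesssim\e^{1.49}$. By H\"older's inequality, their contribution is $\lesssim\e^{1.49\alpha}\Lambda^\kappa+g^{-4\kappa}\e^{1.49}$, which is negligible.

(c) \emph{The first term of $\cS$ in $(E^1)^\alpha\cV^\kappa$.} Take $h=(g^{1/2}\e/d)^\alpha$ in \eqref{indep}. Then $\Lambda^\kappa[h]\lesssim\Lambda^\kappa g^{\alpha/2}\e^\alpha$, which is $\lesssim g^{1/8}\e^\alpha$ for $\alpha=7/8$ and $\lesssim g^{1/100}\e^\alpha$ for $\alpha=1/50$. Also,
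\begin{equation}\label{inner}
g^{-2\kappa}[(\e/d)^\alpha\cW^{2\kappa}]\lesssim g^{-2\kappa}\e\,[d^{-1-\kappa}]\lesssim g^{-2\kappa}\e^\alpha(\e/a)^\kappa a^{-\delta}.
\end{equation}
For type I we have $\alpha=7/8$, and the product of \eqref{inner} with $g^{\alpha/2}$ is $\lesssim g^{1/8}\e^\alpha$. For type II, \eqref{inner} itself is $\lesssim g^{-2}\e^{\alpha+0.005}$.

(d) \emph{The other two terms of $\cS$, for type II.} If $h$ is the $\alpha$-th power of the second term, then $[h]\lesssim\e^\alpha\bar a^{1/10}$, and \eqref{inner} bounds $[h\cW^{2\kappa}]$. Let $m_0=\min\{d/\bar a,\bar a/d\}^{20}$ be the third term. Since $\e^{1/2}a^{-1}(a/\bar a)^{20}\lesssim1$, we have $\cW\lesssim1/m_0$. For $\alpha=7/8$ this gives
\[
[m_0^\alpha]+[m_0^\alpha\cW^{2\kappa}]\lesssim[m_0^{5/8}]\lesssim\bar a^{1-\delta}\lesssim\e^{0.89}.
\]
For $\alpha=1/50$ we have $[m_0^\alpha]\lesssim\bar a^{2/5}$ and $[m_0^\alpha\cW^{2\kappa}]\le[m_0]+[\cW^2]\lesssim\e^{0.04}$. All these bounds are negligible.

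(e) \emph{The term $g^{-4\kappa}\cS$.} For type I, $g^{-4\kappa}[\cS]\lesssim g^{1/2-4\kappa}\e|\log\e|\lesssim g^{1/2}|\log g|\,\e^\alpha$, because $\e\le g^4$. For type II, $[\cS]\lesssim\e^{0.89}$.

This proves \eqref{claim}. If the cell is not weak, then $r'$ is bounded below in terms of $b,g,\e_1$. So the integral in \eqref{claim} with $\alpha=1/50$ is at most $C(b,g,\e_1)$, which is less than $bM\e^{7/8}$ for $M$ large. In every cell we thus have
\[
\iint_{Q_1}\big(M\e'^{\,7/8}+\e'^{\,1/50}\big)\Big(\frac{U'^2}{r'}\Big)^pdxdt\le Cb\,\big(M\e^{7/8}+\e^{1/50}\big).
\]
Return to the original units and sum over the cells. Their overlap is bounded, and the integrand of $\Phi$ varies by a bounded factor on each. We obtain $\Phi'\le Cb\,\Phi\le\Phi/2$.

\emph{Step 4: the remaining estimates.} In the frame of a cell, \eqref{west} gives
\[
D\lesssim\frac1{r'}\sum_\nu(\cW_\nu+\cW_\nu^2)\lesssim r'^{-3}.
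\]
Hence $\mathbb E\iint_{Q_1}D^p\lesssim\sum_\nu([\cW_\nu]+[\cW_\nu^2])$. By \eqref{ints} this is at most $C(b,g,\e_1)\e^{1/50}$, whether or not the cell is weak. Summation gives the bound on $D$.

Now fix a time and integrate over $(-1,1)^3$. We have $\int\cW_\nu^2\,dx+\int\cW_\nu\,dx\lesssim\e$, which yields the last two inequalities in \eqref{fixed}. For the first, \eqref{count} gives $\int E^0dx\le Cb\e$, and $\int\cS_\nu\,dx\lesssim g^{1/2}\e$. It remains to treat the products.

Let $\cW^s$ be the first term of $\cW$. Since $\int(\cW_\nu-\cW_\nu^s)^2dx\lesssim\e^{3/2}$, replacing $\cW_\nu\cW_\mu$ by $\cW_\nu^s\cW_\mu^s$ changes the integral by $\lesssim\e^{5/4}$. If $a_\nu\le a_\mu$ are the two core radii, then
\[
\mathbb E\iint_{Q_2}\cW^s_\nu\cW^s_\mu\,dxdt\lesssim\e\,a_\nu a_\mu .
\]
The integrand changes by a bounded factor during a time $ba_\nu$. So, with the translates of Step 2, $\int\cW_\nu^s\cW_\mu^s\,dx\lesssim\e a_\mu$ at every time. Altogether $\int E'dx\le Cb\e$. Summing over the cells which meet the given time slice, or its part in $\{|x|>\ell+1\}$, we obtain \eqref{fixed}.
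\end{proof}

\begin{theorem}\label{first}
Let $(v,R,r,U,E)$ be a state of finite weight. Assume that $t\mapsto E(t)$ is bounded and continuous in $L^1(\Omega)$, and tends to zero as $t\to0$. Then there is a divergence-free field $w\in C([0,\infty);L^2)$, with $w(0)=0$, such that $u=v+w$ solves the Euler equations weakly for $t>0$,
\[
|\partial_tw|+|\nabla w|+\big(|u||\nabla u|-|v||\nabla v|\big)_+\in L^p_{loc}(\Omega\times[0,\infty)),
\]
and $\|w(t)\|_{L^1}\lesssim\|E(t)\|_{L^1}/\inf U$ for all $t$.
\end{theorem}

\begin{proof}
Iterating Proposition \ref{step}, we obtain velocities $v_{n+1}=v_n+w_n$, with $v_0=v$, stresses $R_n$ and functions $D_n$. By \eqref{fixed},
\[
\|R_n(t)\|_{L^1}+\|w_n(t)\|_{L^2}^2+(\inf U)\|w_n(t)\|_{L^1}\lesssim4^{-n}\|E(t)\|_{L^1}.
\]
Each $w_n$ is smooth for $t>0$. By the last assertion of the proposition, its $L^2$ norm near spatial infinity is small, locally uniformly in time. Thus $w_n\in C([0,\infty);L^2)$ with $w_n(0)=0$, and $w=\sum w_n$ converges in $L^2$, uniformly in time. As $R_n\to0$ in $L^\infty L^1$, the limit $u$ is a weak solution.

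The weights decrease geometrically, so $\sum D_n\in L^p_{loc}(\Omega\times[0,\infty))$. By Definition \ref{state}(ii) and (iv),
\[
|\partial_tw_n|+|\nabla w_n|\le D_n,\qquad|v_{n+1}||\nabla v_{n+1}|\le|v_n||\nabla v_n|+D_n .
\]
Summing in $n$ completes the proof.
\end{proof}

\section{Second existence theorem: the Cauchy problem}\label{s5}

It remains to find a state of finite weight which attains the initial data.

\begin{theorem}\label{main}
For each $\sigma\in(0,1]$ there is $p>1$ with the following property. If $u_0\in L^2(\Omega)$ is divergence free and satisfies \eqref{data}, then \eqref{E} has infinitely many weak solutions $u\in C([0,\infty);L^2(\Omega))$ which satisfy \eqref{reg}. These solutions are tame, and they satisfy \eqref{E} almost everywhere.
\end{theorem}

\begin{proof}
Fix $Y\in C_c^\infty(\Omega\times(0,\infty);\R^3)$. In this proof $C$ may depend on $u_0$, $Y$ and all the parameters. Write $\bar t=\min\{t,1\}$ and $\sigma'=\sigma/10$.

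Let $\varphi$ be an even mollifier, and write $h_\ell=\ell^{-3}h(\cdot/\ell)$. Let $\ell(t)$ be smooth and nondecreasing, equal to $t$ for $t\le1$ and constant for $t\ge2$. Let $\chi(t)$ be a cutoff equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. With $\mathbb P$ the Leray projector and $\bar v=u_0*\varphi_{t^{1/10}}$, we set
\begin{align*}
v&=u_0*\varphi_{\ell(t)}-\mathbb P\di(t\chi\,\bar v\otimes\bar v)+\curl\curl Y,\\
R&=v\otimes v-\partial_t(t\chi\,\bar v\otimes\b v)-\ell'(t)(A+A^T)-\cD\partial_tY,\qquad A_{ij}=u_{0,i}*(x_j\varphi)_{\ell(t)},
\end{align*}
where the second term of $R$ is the time derivative of the same tensor $t\chi\,\bar v\otimes\bar v$ that appears in $v$. Since $\partial_\ell\varphi_\ell=-\di\,(x\varphi)_\ell$ and $\di A^T=0$, the pair $(v,R)$ satisfies Definition \ref{state}(i).

For $t\le1$, the second term of $v$ has $L^2$ norm at most $Ct^{3/4}$. By \eqref{data} we have $\|A\|_{L^1}\le Ct^\sigma$ and $\|v-\bar v\|_{L^2}+\|t\partial_t\bar v\|_{L^2}\le Ct^{\sigma'}$. In all these bounds each derivative costs at most a factor $C/t$. Therefore $v(t)\to u_0$ in $L^2$ as $t\to0$, $\|v(t)\|_{L^2}\le C$, and
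\begin{equation}\label{init}
\bar t^{\,|\gamma|}\|\partial^\gamma v(t)\|_{L^2}\le C\bar t^{\,\sigma'}\quad(|\gamma|\ge1),\qquad\bar t^{\,|\gamma|}\|\partial^\gamma R(t)\|_{L^1}\le C\bar t^{\,\sigma'}\quad(|\gamma|\ge0).
\end{equation}

Equip $\Omega\times(0,\infty)$ with the metric $\bar t^{-2}(dx^2+dt^2)$. For $h\ge0$ let
\[
h^*(z)=\sup_{z'}h(z')e^{-k\dist(z,z')},
\]
where $k$ is a large absolute constant. Then $h^*\ge h$ and $\bar t\,|\nabla_{x,t}h^*|\le kh^*$. For any number $U_0\ge1$ we define
\[
E=\Big(\bar te^{-|x|}+\sum_{|\gamma|\le N}\bar t^{\,|\gamma|}|\partial^\gamma R|\Big)^*,\qquad U=U_0+\frac{\sqrt E}{g^2}+\frac1g\Big(\sum_{|\gamma|\le N+2}\bar t^{\,|\gamma|}|\partial^\gamma v|\Big)^* .
\]
With $r$ a small absolute multiple of $\bar t$, this is a state.

On a unit ball of the metric, Sobolev's inequality bounds the suprema of the scaled derivatives by the averages of finitely many of them. The volumes of balls, and the ratios of values of $\bar t$, grow at most exponentially with the distance. For $k$ large, \eqref{init} and Minkowski's inequality thus give
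\[
\|E(t)\|_{L^1}\le C\bar t^{\,\sigma'},\qquad\|U(t)-U_0\|_{L^2}\le C,\qquad U-U_0\le C\bar t^{-3/2}.
\]
Since $\bar t|\partial_tE|\le kE$, the function $E$ satisfies the hypothesis of Theorem \ref{first}. By H\"older's inequality,
\[
\int_\Omega\e^{1/50}\Big(\frac{U^2}r\Big)^pe^{-|x|}dx\le C(U_0)\,\bar t^{\,\sigma'/50-1-4(p-1)} .
\]
As $\e^{7/8}\le\e^{1/50}$, the weight is finite if $4(p-1)<\sigma'/50$. For such $p$, \eqref{init} also shows that $\partial_tv$, $\nabla v$ and $|v||\nabla v|$ are in $L^p_{loc}(\Omega\times[0,\infty))$.

Theorem \ref{first} now provides a weak solution $u\in C([0,\infty);L^2)$, with $u(0)=u_0$, for which $\partial_tu$, $\nabla u$ and $|u||\nabla u|$ are in $L^p_{loc}(\Omega\times[0,\infty))$. The product rule applies, so that
\[
\di(u\otimes u)=(u\cdot\nabla)u=\omega\times u+\tfrac12\nabla|u|^2 .
\]
The field $\partial_tu+(u\cdot\nabla)u\in L^p_{loc}$ vanishes on divergence-free test fields, so it equals $-\nabla P$ for some $P$. This proves \eqref{reg} and the pointwise equation. Testing with $\curl\phi$, and using
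\[
(u\times\omega)\cdot\curl\phi=\omega\cdot(u\cdot\nabla)\phi-u\cdot(\omega\cdot\nabla)\phi,
\]
we obtain \eqref{weakvor}.

Finally, $\sup_t\|u(t)-v(t)\|_{L^1}\le C/U_0$, with $C$ independent of $U_0$. Since $Y$ and $U_0$ are arbitrary, there are infinitely many solutions.
\end{proof}

These solutions also satisfy the Lagrangian form of the equations.

\begin{cor}
Each solution in Theorem \ref{main} has a unique measure-preserving flow $X$, in the sense of DiPerna and Lions. For almost every $x$, the trajectory $X(x,\cdot)$ belongs to $W^{2,p}_{loc}([0,\infty))$ and
\[
\ddot X(x,t)=-\nabla P(X(x,t),t),\qquad X(x,0)=x,\qquad\dot X(x,0)=u_0(x).
\]
\end{cor}

\begin{proof}
By \cite{DL}, a divergence-free field in $L^1_{loc}W^{1,1}_{loc}\cap L^\infty L^2$ has a unique measure-preserving flow, and bounded solutions of the transport equation with a locally integrable source may be integrated along almost every trajectory. Let $\beta$ be a smooth bounded map with bounded derivative. By the chain rule, $(\partial_t+u\cdot\nabla)\beta(u)=-D\beta(u)\nabla P$. Almost every trajectory is bounded on bounded time intervals and the flow preserves measure, so $\nabla P$ is locally in $L^p$ along almost every trajectory. Integrate along such a trajectory and let $\beta$ tend to the identity.
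\end{proof}

We end with some comments on the scope of the result. First, taking $u_0=0$ shows that tame solutions can start from rest. So neither \eqref{Vor}, nor the pointwise validity of \eqref{E}, nor Newton's law implies uniqueness or conservation of energy. Second, we do not obtain the energy inequality. By weak-strong uniqueness, a tame solution with that property would force $|u||\omega|$ to be locally integrable for the classical solution up to its maximal time of existence, and our method gives no information on this. Third, the exponent $p$ is very close to $1$, the bounds \eqref{reg} are not uniform in time, and symmetries of the data need not be preserved. It would be interesting to determine the largest exponent for which Theorem \ref{main} holds.

\end{document}
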